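\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\D}{\mathcal{D}}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\supp}{supp}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\title[Minimal homeomorphisms in a given isotopy class]{Minimal homeomorphisms in a given isotopy class:\\ a converse to the Lefschetz theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A minimal homeomorphism of a closed manifold has no periodic points, so the Lefschetz numbers of all its iterates vanish. We prove that on a simply connected manifold there is no other obstruction. A diffeomorphism of a closed simply connected manifold is isotopic to a minimal homeomorphism if and only if it has the same characteristic polynomial on the two rational $K$-groups. The minimal homeomorphism can be taken to be smooth away from one point. No circle action is required, and the induced map on $K$-theory may have infinite order and eigenvalues off the unit circle.
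\end{abstract}
\maketitle

\setcounter{section}{-1}

\section{Introduction}

A homeomorphism of a compact metric space is \emph{minimal} if all of its orbits are dense. Deeley, Putnam and Strung \cite{DPS} asked which automorphisms of $K$-theory are induced by minimal homeomorphisms. When the space is a given manifold, the sharpest form of their problem is the following.

\medskip
{\bf Question:} Which isotopy classes on a closed manifold contain a minimal homeomorphism?
\medskip

The Lefschetz fixed point theorem gives a necessary condition on the class of $f$, namely that $L(f^p)=0$ for every $p\ge1$. This is the source of Fuller's obstruction \cite{Ful}, the Euler characteristic.

The known sufficient conditions are of a different nature, since they start from a symmetry or a product structure. Using the method of Anosov and Katok \cite{AK}, Fathi and Herman \cite{FH} found minimal diffeomorphisms in the class of the identity on manifolds with a locally free circle action. Glasner and Weiss \cite{GW} constructed minimal skew products. In \cite{DPS} these methods are extended to maps of finite order that are compatible with a free circle action, such as $\id\times\beta$ on $M\times Y$, where $M$ carries the action and $\beta$ has finite order. See \cite{BK,DSS} for further results on minimal manifolds.

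We answer the question for all diffeomorphisms of simply connected manifolds.

\begin{theorem}\label{main}
Let $M$ be a closed simply connected smooth manifold of positive dimension and let $f$ be a diffeomorphism of $M$. The following are equivalent:
\begin{enumerate}
\item $f$ is isotopic, through homeomorphisms, to a minimal homeomorphism;
\item $f$ is homotopic to a map without periodic points;
\item $L(f^p)=0$ for every $p\geq1$;
\item $f^*$ has the same characteristic polynomial on $K^0(M)\otimes\Q$ and on $K^1(M)\otimes\Q$.
\end{enumerate}
Moreover, the homeomorphism in {\rm(1)} can be chosen to restrict to a $C^\infty$-diffeomorphism $M\setminus\{a\}\to M\setminus\{b\}$ for some points $a,b$.
\end{theorem}

For simply connected manifolds, this removes both hypotheses from the existence result for products quoted above.

\begin{theorem}\label{product}
Let $M$ and $Y$ be closed simply connected smooth manifolds with $\chi(M)=0$. For every diffeomorphism $\beta$ of $Y$, the map $\id_M\times\beta$ is isotopic to a minimal homeomorphism.
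\end{theorem}

Another consequence is that a matrix in $GL_k(\Z)$ is induced on $H^3((S^3)^k)$ by a minimal homeomorphism exactly when $1$ is an eigenvalue. Section \ref{examples} contains this and other examples, including one which shows that simple connectivity cannot be dropped. In contrast to \cite{FH,DPS}, we do not obtain unique ergodicity or smoothness at every point.

To our knowledge, even the implication from (3) to (2) is new. The closest results concern finitely many periods. Kelly \cite{Kel} removed inessential fixed points of homeomorphisms by isotopy in dimension at least five. Jezierski \cite{Jez} removed the fixed points of one given iterate by a homotopy, when the relevant Nielsen numbers vanish. The difficulty in treating all periods is that the successive deformations have no reason to converge.

We overcome this by confining the deformations to a shrinking sequence of balls $H$, each of which meets every orbit. To such a ball we attach a monoid, whose elements are homotopy classes of pseudo-orbits that jump only inside $H$. We call the system \emph{flexible} if, roughly, the class of an orbit segment depends only on its length. In a flexible system, deformations supported in $H$ can cancel periodic orbits and can force every orbit through a prescribed smaller ball. The central point is that they can also make the system flexible with respect to that smaller ball, so that the process can be repeated.

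Cancellation is done by a Whitney trick, an idea used for fixed points in \cite{Kel}. The towers in Section \ref{existence} are variants of those of Bonatti and Crovisier \cite{BC}, and they rely on the general position idea of Kulesza \cite{Kul} and Lindenstrauss \cite{Lin}. Conjugating so that an open set meets every orbit is the basic step of \cite{FH}.

\section{Background}

\subsection{Lefschetz numbers and $K$-theory}
The Chern character identifies $K^0(M)\otimes\Q$ and $K^1(M)\otimes\Q$ naturally with the even and odd rational cohomology. If $\lambda_i$ and $\mu_j$ are the eigenvalues of $f^*$ on these two spaces, then $L(f^p)=\sum\lambda_i^p-\sum\mu_j^p$. The eigenvalues are non-zero, so a Vandermonde determinant shows that (3) and (4) in Theorem \ref{main} are equivalent. Clearly (1) implies (2), and (2) implies (3) by the Lefschetz theorem. It remains to prove that (3) implies (1).

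\subsection{Full sets and general position}
Until Section \ref{finalproof}, $M$ is a closed connected smooth manifold of dimension $n\geq5$ and $g$ is a diffeomorphism of $M$. Orbits are two-sided. We write $A\Subset B$ if $\overline A\subseteq B$. For $H$ open, $\D(H)$ is the group of diffeomorphisms joined to the identity by a smooth isotopy with compact support in $H$.

An open set $G$ is \emph{full} if it meets every orbit. By compactness there is then a number $R$, called a \emph{gap} for $G$, such that any $R$ consecutive points of an orbit include a point of $G$. If an increasing union of open sets is full, then one of the sets is full. A full set remains full for all diffeomorphisms near $g$.

We say that $g$ is \emph{generic} if, at every point of least period $p$, for every $p$, the derivative of $g^p$ is hyperbolic and is not a scalar. Then $g$ has countably many periodic points. We use two standard consequences of transversality.

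\begin{enumerate}
\item[(KS)] If $H$ is full, there are $k_i\in\D(H)$, supported in a common compact subset of $H$ and tending to the identity in the $C^\infty$ topology, such that each $k_ig$ is generic.
\item[(GP)] Let $g$ be generic and let $S$ be a manifold of dimension at most two. A residual set of smooth maps $S\to M$ consists of injective immersions whose image contains no periodic point, meets each orbit at most once, and misses a prescribed countable union of smooth arcs. If the map is kept fixed on a closed set, the same holds on the complement of that set.
\end{enumerate}

Statement (KS) follows from the usual proof of the Kupka--Smale theorem \cite{PdM}. That proof perturbs near just one point of each periodic orbit, and this point can be taken in a fixed full set $H_0\Subset H$. We refer to $k_ig$, for $i$ large, as a \emph{small perturbation} of $g$. Statement (GP) follows from multijet transversality \cite{GG}, since the graph of each $g^j$ has codimension $n>4$ in $M\times M$.

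We also use that a connected open set remains connected after the removal of a closed subset of a finite union of smooth surfaces.

\section{Loops and flexible pairs}

\subsection{The monoid of a pair}
Let $H\subseteq M$ be open. A \emph{$(g,H)$-chain} is a finite sequence $(x_0,x_1,\dots)$ in which, for each $j\geq1$, either $x_j=gx_{j-1}$ or both $x_j$ and $gx_{j-1}$ lie in $H$. If $x_j\neq gx_{j-1}$, we call this pair of points a \emph{jump}. Whenever we speak of a path of chains, or of chains close to a given one, we require that all jumps stay in one compact subset of $H$.

A \emph{loop} of length $\ell$ is a chain $(x_0,\dots,x_{\ell-1})$ with $x_0\in H$ and $gx_{\ell-1}\in H$. Two loops are \emph{homotopic} if they are joined by a path of loops. Under juxtaposition the homotopy classes form a monoid $P(g,H)$, graded by length, whose unit is the empty loop.

A loop without jumps is an \emph{excursion}. For $x\in H\cap g^{-\ell}H$ we write $[x,\ell]$ for the class of $(x,gx,\dots,g^{\ell-1}x)$. The map $g$ will be clear from the context. If $x$ and $g^\ell x$ lie in $G\subseteq H$, we speak of a \emph{$G$-excursion}. The following observations will be used throughout.

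\begin{enumerate}
\item[(a)] Chains, loops and $P(g,H)$ do not change when $g$ is replaced by an element of the coset $\D(H)g$. A gap for $H$ remains a gap.
\item[(b)] A loop can be cut into two loops before any of its points that lies in $H$. In particular, it is a product of excursions.
\item[(c)] Loops close to a given loop are homotopic to it. Indeed, cut the given loop at all its points in $H$. A nearby loop can jump only at these places, and we move the initial point of each piece.
\item[(d)] Reversing sequences gives an anti-isomorphism $P(g,H)\to P(g^{-1},g^{-1}H)$ that takes excursions to excursions.
\end{enumerate}

\subsection{Flexibility}

\begin{definition}\label{flex}
Let $H$ be open, full, connected and simply connected. The pair $(g,H)$ is \emph{flexible} if there are a submonoid $Q\subseteq P(g,H)$ and integers $m_0,m_1\geq1$ such that:
\begin{enumerate}
\item[(F1)] $Q$ has at most one element $q_m$ of each length $m$, this element exists for $m\geq m_0$, and $I=\{q_m\mid m\geq m_0\}$ is a two-sided ideal of $P(g,H)$;
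\item[(F2)] every orbit contains an excursion of length at most $m_1$ whose class is in $I$;
\item[(F3)] every periodic orbit, of least period $p$, contains a point $x\in H$ with $[x,p]\in Q$.
\end{enumerate}
Increasing $m_1$, we always assume that $m_1\geq2m_0+R$, where $R$ is a gap for $H$.
\end{definition}

For $p\geq m_1$, condition (F3) follows from the other two. If $M$ is simply connected, then $(g,M)$ is flexible for every $g$, because any two loops of the same length are homotopic. By (d), $(g,H)$ is flexible if and only if $(g^{-1},g^{-1}H)$ is.

\begin{lemma}\label{small}
Small perturbations of a flexible pair are flexible, with the same $Q,m_0,m_1$.
\end{lemma}

\begin{proof}
The initial points of the excursions in (F2) form a full open set. We may therefore restrict to compact families of these excursions, and (F2) persists by (c).

Suppose that (F3) fails for $k_ig$ along a subsequence. Passing to a further subsequence, the offending orbits have the same least period $p<m_1$ and converge to a periodic orbit of $g$, of least period $p'$ dividing $p$. Choose $x$ on it with $[x,p']\in Q$. By (c), the offending orbits eventually carry the class $[x,p']^{p/p'}\in Q$, a contradiction.
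\end{proof}

If $G$ is a full open set, the lengths of the $G$-excursions have greatest common divisor one. Indeed, if $d$ divides all of them, the time needed to reach $G$ defines a locally constant map $M\to\Z/d\Z$ that changes by one under $g$. Since $M$ is connected, $d=1$. Hence every sufficiently large integer is a sum of such lengths.

\begin{lemma}\label{criterion}
Let $H$ be open, connected and simply connected, and let $G\subseteq H$ be open and full. Suppose that the classes of all $G$-excursions lie in a submonoid $Q\subseteq P(g,H)$ with at most one element of each length. Then $(g,H)$ is flexible.
\end{lemma}

\begin{proof}
Let $R$ be a gap for $G$, choose $F$ such that $q_m$ exists for $m\geq F$, and put $m_0=F+R$. For $m\geq m_0$ and $x\in H$ define
\[
\pi_m(x)=[x,t]\,q_{m-t},\qquad\text{where }0\le t\le m-F\text{ and }g^tx\in G.
\]
This is independent of $t$, since the excursion between two such times has its class in $Q$. So $\pi_m$ is locally constant. It equals $q_m$ on $G$, and hence on all of $H$. For any excursion we obtain
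\[
[x,\ell]\,q_m=[x,\ell]\,\pi_m(g^\ell x)=\pi_{m+\ell}(x)=q_{m+\ell}.
\]
Using backward orbits, we get $q_m[x,\ell]=q_{m+\ell}$ in the same way. By (b), $I$ is an ideal. Conditions (F2) and (F3) hold because every orbit visits $G$ with bounded gaps.
\end{proof}

\subsection{Turning chains into orbits}
The next lemma replaces the jumps in a path of chains by a deformation of $g$ with very thin support. Jumps inside a smaller set $E$ may be retained. When $E$ is empty, a $(g,E)$-chain is simply an orbit segment.

\begin{lemma}\label{realize}
Let $g$ be generic, let $H$ be open, connected and simply connected, and let $E\subseteq H$ be open and connected, or empty. Consider finitely many paths $c(s)$, $s\in[0,1]$, of $(g,H)$-chains with at most $\ell+1$ points, each path being constant near its ends. Call an end \emph{marked} if it is a $(g,E)$-chain.

Then there are paths $\tilde c$ of $(g,H)$-chains arbitrarily close to the given ones, a compact smooth surface $\Delta$ with $g^j\Delta\cap\Delta=\emptyset$ for all $j\neq0$, and a compact set $\Lambda\subseteq H\cap\bigcup_{j=1}^\ell g^j\Delta$, such that:
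\begin{enumerate}
\item at a marked end, $\tilde c$ jumps only at indices where $c$ does, and the $g$-orbits of its points miss $\Lambda$;
\item for every open $N$ with $\Lambda\subseteq N\subseteq H$, there is $k\in\D(N)$ such that each $\tilde c$ is a path of $(kg,E)$-chains.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider one of the paths, $c(s)=(x_j(s))_j$. The closure $J_j$ of $\{s\mid x_j(s)\neq gx_{j-1}(s)\}$ lies in the open set $\{s\mid x_j(s)\in H\}$. Choose a smooth function $\chi_j\geq0$ supported in that open set, such that $\{\chi_j>0\}$ contains $J_j$ and is a finite union of intervals with disjoint closures. We require that $\supp\chi_j$ contain $0$ or $1$ only if $J_j$ does. Put
\[
r_j=\chi_1+\dots+\chi_j,\qquad D_j=\{(s,r)\mid s\in\supp\chi_j,\ r_{j-1}(s)\le r\le r_j(s)\}.
\]
Each $D_j$ is a finite union of discs, and all these discs have disjoint interiors.

Define $u(s,r_j(s))=g^{-j}x_j(s)$. This is consistent, because there is no jump where $r_{j-1}=r_j$. Extend $u$ over the vertical sides of $D_j$ at $s=0,1$, if there are any, by paths in $g^{-j}H$. At marked ends choose these paths in $g^{-j}E$. As $H$ is simply connected, $u$ extends over $D_j$ with
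\[
g^ju(D_j)\subseteq H.
\]
The domain of $u$ is now a retract of the plane, so $u$ extends to a large closed disc containing this domain in its interior.

Do this for each path. By (GP), approximate all the maps $u$ simultaneously by smooth embeddings with disjoint images, whose union $\Delta$ is disjoint from its iterates. The inclusions into $H$ and $E$ persist. Define $\tilde c$ by $\tilde x_j(s)=g^ju(s,r_j(s))$.

Choose a closed neighbourhood in $[0,1]$ of the marked ends, over which each $g^ju$ maps $D_j$ into $E$. Let $\theta\colon[0,1]\to[0,1]$ be smooth, zero near the marked ends, and one outside this neighbourhood. Let $\Lambda$ be the union, over all paths and all $j$, of the sets
\[
g^ju\bigl(D_j\cap(\supp\theta\times\R)\bigr).
\]
Then (1) holds.

Given $N$, transport the vector field $\theta\chi_j\,\partial_r$ by $g^ju$ and cut it off outside a small neighbourhood of the set just displayed. The surfaces $g^j\Delta$ are disjoint, so these fields extend to one vector field on $M$ with compact support in $N$. Its time-one map $k$ satisfies
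\[
kg\,\tilde x_{j-1}(s)=g^ju\bigl(s,\,r_{j-1}(s)+\theta(s)\chi_j(s)\bigr).
\]
This point equals $\tilde x_j(s)$ unless $\theta(s)<1$ and $\chi_j(s)>0$. In that case both points lie in a fixed compact subset of $E$.
\end{proof}

\begin{remark}\label{thin}
The set $N$ is chosen after $\Lambda$, and this gives control over all orbits of $kg$. Given $W$, take an open set $B\supseteq\Delta$ such that the sets $g^jB$, $-W\le j\le\ell+W$, are pairwise disjoint, and take $N\subseteq\bigcup_{j=1}^\ell g^jB$. Then $k$ preserves each of these sets, so $(kg)^jB=g^jB$ in this range.

Consequently, an orbit of $kg$ that misses $B$ is an orbit of $g$. An orbit that meets $B$ contains $W$ consecutive points of an orbit of $g$ and, if periodic, has period greater than $W$. The periodic points of period at most $W$, and the derivatives along their orbits, are unchanged. If $(g,H)$ is flexible and $W$ is large, then any $W$ consecutive points of a $g$-orbit contain an excursion as in (F2). In that case $(kg,H)$ is flexible with the same $Q,m_0,m_1$.
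\end{remark}

\section{Removing periodic points}

\subsection{Statement of the result}

\begin{proposition}\label{remove}
Suppose that $(g,H)$ is flexible and that $L(g^p)=0$ for all $p\geq1$. For every $T$ there is a generic $g'\in\D(H)g$, without periodic points of period at most $T$, such that $(g',H)$ is flexible with the same $Q,m_0,m_1$.
\end{proposition}

It will be important that $m_1$ does not grow with $T$.

\subsection{Proof of the result}
The \emph{index} of a hyperbolic point of least period $p$ is the sign of $\det(1-Dg^p)$. It is constant along the orbit. We begin with the Whitney trick.

\begin{lemma}\label{whitney}
Let $g$ be generic and let $H$ be open, connected and simply connected. Let $x,y$ be points of least period $p$ and opposite index in a connected open set $O\subseteq H\cap g^{-p}H$. For every $W\geq p$ there are an open set $N\subseteq H$ containing $x,y$, and $k\in\D(N)$, such that:
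\begin{enumerate}
\item if $z,g^jz\in N$ with $0<j\le W$, then $p$ divides $j$ and $z,g^pz,\dots,g^{j-p}z\in O$;
\item $kg^p$ has no fixed point in $N$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\sigma=g^p$. Choose a smooth embedded arc $\gamma\colon[-2,2]\to O$ with $\gamma(-1)=x$ and $\gamma(1)=y$, such that $\gamma'(\pm1)$ are not eigenvectors of $D\sigma$. By (GP) we may assume that $\gamma$ meets each orbit at most once and has no periodic points except $x,y$. Then $\gamma$ and $\sigma\gamma$ meet only at $x$ and $y$, where their tangents are independent.

Since $H$ is simply connected and $n\geq5$, the two arcs bound an embedded Whitney disc $\Sigma\subseteq H$, as in \cite[\S6]{Mil}. Trivializing its normal bundle, we get coordinates $(s,t,v)\in\R\times\R\times\R^{n-2}$ near $\Sigma$ in which
\[
\gamma(s)=(s,0,0),\qquad\sigma\gamma(s)=(s,1-s^2,0),\qquad\Sigma=\{0\le t\le1-s^2,\ v=0\}.
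\]
Let $\pi(s,t,v)=(s,v)$. The map $\Phi=\pi\sigma-\pi$ is defined near $\gamma([-1,1])$ and vanishes on $\gamma$. Let $A(s)$ be its derivative at $\gamma(s)$ with respect to $(t,v)$, a square matrix of size $n-1$.

We claim that the coordinates can be chosen so that $A(s)$ is invertible for all $s\in[-1,1]$. At $s=\pm1$ the first column of $D\sigma-1$ is $(0,-2s,0)$, and so
\[
\det(D\sigma-1)=2s\det A(s).
\]
As the indices are opposite, $\det A(-1)$ and $\det A(1)$ have the same sign.

Near the arc $\sigma\gamma((-1,1))$ use the coordinates $(s,w)$, where $w=(t-1+s^2,v)$. We may change the chart near a compact part of this arc by a diffeomorphism that fixes the arc pointwise and has derivative
\[
\begin{pmatrix}1&b(s)\\0&C(s)\end{pmatrix}
\]
along it, with $b$ arbitrary and $C$ close to the identity. Such a diffeomorphism is obtained by cutting off vector fields that are linear in $w$. The derivative of $w\circ\sigma$ with respect to $(t,v)$ is invertible along $\gamma$. Therefore, away from $s=\pm1$, we can change the first row of $A(s)$ arbitrarily and the other rows by arbitrary small amounts.

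First make the last $n-2$ rows independent for all $s$, which is possible because dependence has codimension two. The first rows that give the determinant the required sign then form an open half-space, so we can choose one by a partition of unity. This proves the claim.

Next perturb the chart slightly, keeping both arcs fixed, so that the interior of $\Sigma$ satisfies (GP) and misses the iterates of $\gamma$. The claim persists. Hence $\gamma([-1,1])$ has an open neighbourhood $O'\subseteq O$ in which $\Phi$ vanishes only on $\gamma$. If $z,g^jz\in\Sigma$ and $j>0$, then either $z\in\gamma([-1,1])$ and $j=p$, or $z\in\{x,y\}$ and $p$ divides $j$. By compactness, a small neighbourhood $N$ of $\Sigma$ satisfies (1), even with $O'$ in place of $O$.

Let $\eta\geq0$ be smooth, positive on $\Sigma$ and compactly supported in $N$. Let $k$ be the flow of $-\eta\,\partial_t$ for a time so long that $k(\Sigma)\subseteq\{t<0\}$. Suppose that $k\sigma z=z\in N$. Then $\sigma z\in N$, so $z\in O'$. Since $k$ preserves $\pi$, we have $\Phi(z)=0$, and thus $z=\gamma(s)$ for some $s$. Now $\sigma z$ lies in $\Sigma$ or in $\{t<0\}$. In both cases $k\sigma z\in\{t<0\}$, which contradicts $k\sigma z=z$.
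\end{proof}

\begin{proof}[Proof of Proposition \ref{remove}]
By (KS) and Lemma \ref{small}, assume that $g$ is generic. Let $p$ be the smallest period that occurs. It suffices to reduce the finite number of points of period $p$, creating none of smaller period and retaining genericity and the data $Q,m_0,m_1$. Since $L(g^p)=0$, there are two orbits of period $p$ with opposite indices.

{\bf Step 1: joining the orbits by loops.}
Call a loop of length $p$ \emph{admissible} if its class is in $Q$ and, in case $p>m_1$, it begins with a loop of length at most $m_1$ whose class is in $I$. We claim that the two orbits contain points $x,y\in H$ whose excursions of length $p$ are joined by a path of admissible loops. If $p\le m_1$, this follows from (F1) and (F3).

Suppose that $p>m_1$. By (F2), choose $x$ on the first orbit with $[x,\ell]\in I$ and $\ell\le m_1$. Prolonging this excursion if necessary, we may assume that $2m_0\le\ell\le m_1$. Fix loops $a$ and $b$ of classes $q_{m_0}$ and $q_{p-m_0}$. Deform the first $\ell$ points to $a$ followed by a loop of class $q_{\ell-m_0}\in I$. Everything after $a$ now has its class in $I$, so it can be deformed to $b$ while $a$ stays fixed. This joins the first excursion to $ab$ through admissible loops. The same applies to the second orbit.

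{\bf Step 2: joining the orbits by excursions.}
For $g'\in\D(H)g$, let $O(g')$ be the open set of initial points of admissible excursions of $g'$. Append to each loop in our path the image under $g$ of its last point, and apply Lemma \ref{realize} with $E=\emptyset$. Both ends are marked. By (c), the initial points of $\tilde c$ form a path in $O(kg)$, from a point $\tilde x$ near $x$ to a point $\tilde y$ near $y$.

The orbits of $x,\tilde x,y,\tilde y$ miss $\Lambda$. Join $x$ to $\tilde x$, and $y$ to $\tilde y$, by paths in $O(g)\setminus\bigcup_{j=0}^pg^{-j}\Lambda$. Choose $N$ to miss these paths and their first $p$ iterates, and as in Remark \ref{thin}. Then $x$ and $y$ lie in one component of $O(kg)$. This persists for their continuations under a small perturbation. We may therefore assume that $g$ is generic and that $x,y$ lie in one component $O$ of $O(g)$.

{\bf Step 3: cancellation.}
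Take $W\geq\max(p,m_1)$ such that any $W$ consecutive points of an orbit contain an excursion as in (F2). Apply Lemma \ref{whitney} and put $g'=kg$. By its two conclusions, no periodic orbit of $g'$ of period at most $p$ meets $N$. Orbits that miss $N$ are orbits of $g$. Thus the orbits of $x$ and $y$ have been removed, and no orbit of period at most $p$ has been created.

We check (F2) and (F3) for an orbit of $g'$ that meets $N$. If some visit to $N$ is followed by $W$ points outside $N$, then (F2) holds, and (F3) follows because any period exceeds $m_1$. Otherwise, by Lemma \ref{whitney}(1), the orbit is a juxtaposition of admissible loops from that visit onwards, and all its visits to $N$ occur at multiples of $p$. This gives (F3). It gives (F2) by admissibility if $p>m_1$. If $p\le m_1$, some power of $q_p$ has length between $m_0$ and $m_1$, and (F2) follows again.

A small perturbation restores genericity without changing the number of points of period at most $p$.
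\end{proof}

\section{The existence result}\label{existence}

\subsection{Statement of the inductive step}

\begin{proposition}\label{step}
Suppose that $(g,H)$ is flexible and that $L(g^p)=0$ for all $p\geq1$. For every non-empty open set $U\subseteq H$ there are $g'\in\D(H)g$ and an open ball $Z\Subset U$ such that $(g',Z)$ is flexible.
\end{proposition}

\subsection{Proof of the inductive step}
We need two lemmas about towers. A \emph{cube} is the image of a closed Euclidean cube in a smooth chart.

\begin{lemma}\label{cubes}
Let $g$ be generic, without periodic points of period at most $T$. Let $O_1,\dots,O_r$ be open sets with full union. Then there is a finite family of arbitrarily small cubes $V_a$, each contained in some $O_i$, such that $\bigcup\Int V_a$ is full and the sets $g^jV_a$, $0\le j\le T$, are pairwise disjoint.
\end{lemma}

\begin{proof}
Choose small coordinate balls $S_1,\dots,S_e$ with full union, each inside some $O_i$ and disjoint from its first $T$ iterates. Let $\Theta_i$ be the set of points of $S_i$ with at least one rational coordinate.

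We can arrange that every orbit visits $\Theta_i$ at only finitely many times. To do so, add to each coordinate a small polynomial of degree at most $n$. These polynomials take arbitrary values at any $n+1$ distinct points. On the other hand, the $(n+1)$-tuples of distinct points on a common orbit form countably many manifolds of dimension $n$. By Sard's theorem, for almost every polynomial the new coordinate is rational at no more than $n$ points of any orbit. For almost every polynomial it is also irrational at all periodic points.

Suppose that cubes with rational vertices have been chosen in $S_1,\dots,S_{i-1}$, with the required disjointness. Suppose also that their union $A$ makes $\Int A\cup S_i\cup\dots\cup S_e$ full. An orbit missing $\Int A\cup S_{i+1}\cup\dots\cup S_e$ visits $S_i$ at infinitely many times, but $A\cup\Theta_i$ at only finitely many. It therefore meets $S'\setminus\Theta_i$, where
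\[
S'=S_i\setminus\bigcup_{|j|\le T}g^jA.
\]
The set $S'\setminus\Theta_i$ is covered by disjoint open dyadic cubes contained in $S'$. By compactness, we can replace $S_i$ by the interiors of finitely many slightly smaller closed cubes with rational vertices, keeping the union full. Induction on $i$ completes the proof.
\end{proof}

\begin{lemma}\label{towers}
Let $g$ be generic, without periodic points of period at most $2\ell$. Let $O_1,\dots,O_r$ be connected open sets with full union, and let $Y_i\subseteq O_i$ be non-empty and open. Then there are open sets $V_i\subseteq B_i\subseteq O_i$ and $c_i\in\D(B_i)$ such that:
\begin{enumerate}
\item the sets $g^jB_i$, for $0\le j\le\ell$ and $1\le i\le r$, are pairwise disjoint;
\item $\bigcup V_i$ is full and $c_i(V_i)\Subset Y_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose connected open sets $O_i'\Subset O_i$ that meet $Y_i$ and have full union. Apply Lemma \ref{cubes} to them with $T=2\ell$, and assign each cube to one set $O'_i$ containing it. The iterates $g^jV$, $|j|\le\ell$, of all the cubes are disjoint and as small as we wish. In particular, we may assume that they do not cover $Y_i\cap O_i'$, and that those meeting $O_i'$ lie in $O_i$.

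For a cube $V$ assigned to $i$, take a path in $O_i'$ from $\Int V$ to an uncovered point of $Y_i$. Divert it within $O_i$ around all these iterates, except $V$ itself. By (GP), make the resulting paths disjoint arcs whose union is disjoint from its iterates. Let $C_i$ be the union of the cubes assigned to $i$ and their arcs. The compact sets $g^jC_i$, $0\le j\le\ell$, are pairwise disjoint, so small neighbourhoods $B_i$ of $C_i$ satisfy (1).

Let $V_i$ be the union of the interiors of the cubes assigned to $i$. The map $c_i$ shrinks each of these cubes towards the start of its arc and then slides it along the arc into $Y_i$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{step}]
The set on which the first return time to $H$ takes its least value $\tau$ over $U$ is open. Let $Z$ be an open ball with closure in this set. For $z\in Z$, the excursion
\[
w_z=(z,gz,\dots,g^{\tau-1}z)
\]
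is the same for all maps in $\D(H)g$. Let $I\subseteq P(g,H)$ be the ideal in (F1).

\medskip
{\bf Step 1: making $Z$ full.}
We show that $g$ can be replaced by a generic element of $\D(H)g$ for which there is a full open set $G\Subset Z$ with the following property:
\begin{equation}\label{dagger}
\text{every $G$-excursion of positive length is $w_z$ followed by a loop with class in $I$.}
\end{equation}

Let $\ell^*=m_1+\tau$. By Proposition \ref{remove}, assume that $g$ is generic and has no periodic points of period at most $2\ell^*$. After prolonging the excursions in (F2) where necessary, every orbit contains an excursion with class in $I$ and length in $[m_0+\tau,\ell^*]$. So there are finitely many integers $\ell_i$ in this interval, and components $S_i$ of $H\cap g^{-\ell_i}H$ of class $q_{\ell_i}$, with full union.

Fix $z\in Z$. Since $q_{\ell_i}=[w_z]\,q_{\ell_i-\tau}$, a path of loops joins an excursion starting in $S_i$ to $w_z$ followed by a loop with class in $I$. Append the image of the last point, and apply Lemma \ref{realize} to these paths with $E=\emptyset$. Let $\tilde x_i\in S_i$ be the first point of the $i$-th chain $\tilde c(0)$.

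The sets $S_i\setminus\bigcup_{j=0}^{\ell_i}g^{-j}\Lambda$ are connected and contain $\tilde x_i$. Their union is full, since an orbit visits $\Lambda$ only finitely many times. Choose connected open sets $S_i'\ni\tilde x_i$ with closure inside them, whose union is still full. Choose $N$ to miss $g^jS_i'$ for $0\le j\le\ell_i$, and as in Remark \ref{thin} with $W$ large.

Then $g_1=kg$ has no periodic points of period at most $2\ell^*$, and $\bigcup S_i'$ is full for $g_1$. Let $O_i$ be the component of $H\cap g_1^{-\ell_i}H$ containing $S_i'$. It contains the first points of all chains in the $i$-th path $\tilde c$. By (c), the open set
\[
Y_i=\{z\in Z\cap O_i\mid[g_1^\tau z,\ell_i-\tau]\in I\}
\]
is non-empty. These properties survive a small perturbation, so we may assume that $g_1$ is generic.

Apply Lemma \ref{towers} to $g_1$ and $\ell^*$. Let $h$ be $g_1^jc_ig_1^{-j}$ on $g_1^jB_i$ for $0\le j<\ell_i$, and the identity elsewhere. Put $g_2=hg_1h^{-1}$, which is again generic. The map $g_2g_1^{-1}$ equals $c_i$ on $B_i$, equals $g_1^{\ell_i}c_i^{-1}g_1^{-\ell_i}$ on $g_1^{\ell_i}B_i$, and is the identity elsewhere. Both sets lie in $H$, so $g_2\in\D(H)g$.

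The set $G=h(\bigcup V_i)=\bigcup c_i(V_i)\Subset Z$ is full for $g_2$. If $z\in c_i(V_i)$ and $0<j<\ell_i$, then $g_2^jz=g_1^jz\notin G$. Since $z\in Y_i$ and $I$ is an ideal, \eqref{dagger} holds. From now on we write $g$ for $g_2$.

\medskip
{\bf Step 2: imposing finitely many relations.}
Let $R$ be a gap for $G$. A $G$-excursion that ends at its first return to $G$ has length at most $R$. The compact set $\overline G\cap g^{-m}\overline G$ meets only finitely many components of $Z\cap g^{-m}Z$. Hence the initial points of first-return excursions lie in finitely many components
\[
A_i\subseteq Z\cap g^{-n_i}Z,\qquad i=1,\dots,r,
\]
where $n_i$ is the length. We keep only components that contain such a point, and fix one first-return excursion for each.

Regard $i$ as a letter of length $n_i$. On the free monoid on these letters, equality of length is a congruence generated by finitely many relations. Indeed, after imposing commutativity this is R\'edei's theorem \cite{Red}, which states that every congruence on a finitely generated commutative monoid is finitely generated. Fix such relations between non-empty words, and let $\ell$ bound their lengths.

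Represent the two words in a relation by juxtaposing the fixed excursions. The results are $(g,Z)$-loops of the same length. By \eqref{dagger}, they have the form $w_zb$ and $w_{z'}b'$, where $b$ and $b'$ have their classes in $I$. By (F1), $b$ and $b'$ are homotopic as $(g,H)$-loops. Moving $z$ to $z'$ within $Z$, we obtain a path of $(g,H)$-loops whose first point stays in $Z$. Append a further point, which moves in $Z$ and at both ends of the path is the image of the preceding point.

Apply Lemma \ref{realize} to these paths with $E=Z$. All ends are marked. We take the approximation so close that first and last points remain in $Z$, and that the pieces of the ends still begin in the appropriate sets $A_i$.

Choose $F$ such that every integer at least $F$ is the length of a word, and put
\[
T=\ell+R+F,\qquad T'=T+F+R,\qquad W=2T'+R.
\]
Take $B\supseteq\Delta$ as in Remark \ref{thin} for this $W$. Choose an open set $B_0$ with $\Delta\subseteq B_0\Subset B$, and let $N_0=\bigcup_{j=1}^\ell g^jB_0$. Call an orbit segment \emph{clean} if it misses $N_0$. For an excursion of length $m$ from $x$, we include the point at time $m$ in this requirement.

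The open set $A_i\setminus\bigcup_{j=0}^{n_i}g^{-j}\Lambda$ is connected. The initial points of clean first-return excursions with letter $i$ lie in a compact subset of it. It also contains the initial points of the finitely many pieces with letter $i$ at the ends of the paths $\tilde c$. Choose a compact path connected subset $K_i$ containing all these points.

Only now choose $N\subseteq N_0\cap H$, missing $g^jK_i$ for $0\le j\le n_i$. Let $k$ be given by Lemma \ref{realize}, and put $g'=kg$.

The excursions of $g$ of length $n_i$ from $K_i$ are excursions of $g'$, and they define a single class in $P(g',Z)$. The paths $\tilde c$, with their last points deleted, show that these $r$ classes satisfy our relations. So they generate a submonoid $Q'\subseteq P(g',Z)$ with at most one element $q'_m$ of each length, and $q'_m$ exists for $m\geq F$. A clean segment of a $g'$-orbit is a segment of a $g$-orbit. Hence every clean $G$-excursion of $g'$ has its class in $Q'$.

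\medskip
{\bf Step 3: absorbing the new excursions.}
The map $k$ creates excursions that are not clean, and we have imposed no relations on them. We show that none are needed. In this step all orbits are orbits of $g'$ and all classes are in $P(g',Z)$.

For $x\in B$, the orbit of $x$ is clean on the time intervals $[-W,0]$ and $(\ell,\ell+W]$. So it visits $G$ at some time $s\in(-R,0]$ and at some time $t\in(\ell,\ell+R]$. Let $e=[g'^sx,t-s]$ and put
\[
\pi(x)=q'_{T+s}\;e\;q'_{T-t}.
\]
Changing $s$ or $t$ changes $e$ by a clean $G$-excursion, so $\pi(x)$ does not depend on these choices. Thus $\pi$ is locally constant on $B$.

If $x\in B\setminus B_0$, the whole segment is clean, and $\pi(x)=q'_{2T}$. Every component of $B$ contains such a point, because $B_0\Subset B\neq M$ and $M$ is connected. Therefore $\pi=q'_{2T}$ on all of $B$. It follows that, for each class $e$ as above,
\begin{equation}\label{absorb}
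q'_a\,e\,q'_b\in Q'\qquad\text{whenever }a,b\geq T+F.
\end{equation}

Let $G'$ be the open set of points of $G$ whose orbit misses $\overline{N_0}$ at all times $|j|\le T'$. Every orbit has $W$ consecutive points outside $\overline{N_0}$, so $G'$ is full.

Consider a $G'$-excursion. Its visits to $N_0$ come in blocks of $\ell$ consecutive times, each block following a visit to $B_0$. The blocks are more than $W$ apart and more than $T'$ from the two ends. If there are no blocks, the class lies in $Q'$. Otherwise the class has the form
\[
q'_{a_0}\,e_1\,q'_{a_1}\cdots e_d\,q'_{a_d},
\]
where each $e_j$ is as above and each $a_j\geq T'-R=T+F$. Repeated use of \eqref{absorb} shows that it lies in $Q'$. By Lemma \ref{criterion}, $(g',Z)$ is flexible.
\end{proof}

\subsection{Proof of the main theorem}\label{finalproof}

\begin{proof}[Proof of Theorem \ref{main}]
Assume (3), and hence (4). In dimensions two and four the odd rational cohomology of $M$ vanishes, so (4) is impossible. In dimension three, $M$ is $S^3$ by the Poincar\'e conjecture \cite{MT}, and $L(f)=0$ says that $f$ preserves orientation. All such diffeomorphisms are isotopic \cite{Cer}, and one of them is minimal \cite[Th\'eor\`eme 1]{FH}. So assume that $n\geq5$.

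Let $U_0,U_1,\dots$ be a basis of non-empty open sets. We construct flexible pairs $(g_i,H_i)$ with $g_{i+1}\in\D(H_i)g_i$, starting from $(g_0,H_0)=(f,M)$. Write $J_i=g_i^{-1}H_i$. Since $g_i$ is isotopic to $f$, condition (4) holds for both $g_i$ and $g_i^{-1}$.

Given $(g_i,H_i)$, let $j_i\geq0$ be the least integer for which
\[
U_i'=H_i\cap g_i^{-j_i}U_i
\]
is non-empty. By this choice, $g_i^jU_i'$ misses $H_i$ for $0<j\le j_i$. Proposition \ref{step} gives a flexible pair $(g',Z)$, where $Z\Subset U_i'$ has diameter less than $2^{-i}$.

Now apply Proposition \ref{step} to the flexible pair $(g'^{-1},g'^{-1}Z)$. It gives a flexible pair $(g_{i+1}^{-1},J_{i+1})$, where $g_{i+1}\in\D(Z)g'$ and $J_{i+1}\Subset g'^{-1}Z\subseteq J_i$ is a ball of diameter less than $2^{-i}$. Put $H_{i+1}=g_{i+1}J_{i+1}\subseteq Z$. Then $(g_{i+1},H_{i+1})$ is flexible.

The balls $J_i$ shrink to a point $a$ and the balls $H_i$ shrink to a point $b$. Also $g_{i+1}=g_i$ outside $J_i$. Define $\alpha=g_i$ on $M\setminus J_i$, and $\alpha(a)=b$. Then $\alpha$ is a diffeomorphism from $M\setminus\{a\}$ onto $M\setminus\{b\}$, and hence a homeomorphism of $M$. It satisfies $\alpha(J_i)=H_i$. The homeomorphism $\alpha g_2^{-1}$ has compact support in the ball $H_1$. By the Alexander trick, $\alpha$ is isotopic to $g_2$ and so to $f$.

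Finally, a forward orbit of $\alpha$ agrees with a forward orbit of $g_{i+1}$ until it enters $J_{i+1}$. It does enter this set, since $H_{i+1}$ is full for $g_{i+1}$. Its next point lies in $H_{i+1}\subseteq U_i'$. From there it follows $g_i$ for $j_i$ steps and arrives in $U_i$. Thus every orbit meets every $U_i$, and $\alpha$ is minimal.
\end{proof}

\section{Induced automorphisms on $K$-theory and cohomology}\label{examples}

\begin{proof}[Proof of Theorem \ref{product}]
We have $L((\id_M\times\beta)^p)=\chi(M)L(\beta^p)=0$, so Theorem \ref{main} applies.
\end{proof}

\begin{example}\label{spheres}
Regard $S^3$ as the group of unit quaternions and let $M=(S^3)^k$. Permuting the coordinates, inverting one of them, and multiplying one by another are diffeomorphisms. They induce generators of $GL_k(\Z)$ on $H^3(M)\cong\Z^k$.

The cohomology of $M$ is the exterior algebra on $H^3(M)$. So a map $f$ inducing $A$ has $L(f^p)=\det(1-A^p)$. Hence $A\in GL_k(\Z)$ is induced by a minimal homeomorphism if and only if $1$ is an eigenvalue of $A$. For instance, a minimal homeomorphism of $S^3\times S^3\times S^3$ induces
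\[
A=\begin{pmatrix}1&0&0\\0&2&1\\0&1&1\end{pmatrix}.
\]
Its action on $K$-theory has spectral radius greater than one.
\end{example}

\begin{example}
Let $f$ be an orientation-preserving diffeomorphism of a closed simply connected $5$-manifold, and let $A$ be its action on $H^2(M;\Q)$. By Poincar\'e duality, the eigenvalues on $H^3(M;\Q)$ are those of $A^{-1}$. So $f$ is isotopic to a minimal homeomorphism if and only if $A$ and $A^{-1}$ have the same characteristic polynomial.

Similarly, every orientation-preserving diffeomorphism of an odd-dimensional simply connected rational homology sphere is isotopic to a minimal homeomorphism, whatever its action on torsion.
\end{example}

\begin{example}
Simple connectivity cannot be omitted from Theorem \ref{main}. Let the matrix $A$ displayed in Example \ref{spheres} act on the torus $\mathbb T^3$. All Lefschetz numbers vanish, and composing with an irrational translation in the first coordinate removes all periodic points.

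However, by Franks' theorem \cite{Fra}, every homeomorphism homotopic to $A$ is semiconjugate to the hyperbolic block acting on $\mathbb T^2$, by a map homotopic to the projection. Such a map is onto. The preimage of the origin is therefore a non-empty proper closed invariant set, and the homeomorphism is not minimal. The same argument applies to the product of $A$ with the identity on any torus.
\end{example}

\end{document}
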